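\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\step}[2]{\bigskip\noindent\textbf{Step #1:} \emph{#2}\par\smallskip}

\title{Pricing of Displacement in Online Transportation Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a system of $k$ parking garages in a metric space, a driver who takes a
space may force later drivers to park far from their destinations. We
represent this effect by an ancillary cost and let each driver pay for her
marginal contribution to it. We show that the resulting assignment, which is
that of the work function algorithm, costs at most $2k-1$ times the offline
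optimum, for arbitrary capacities and convex occupancy costs. This proves a
1998 conjecture of Kalyanasundaram and Pruhs on the online transportation
problem. We then consider prices that must be posted before the next
destination is known. We construct deterministic posted prices under which
$T$ selfish drivers incur at most $2T-1$ times the optimal cost, in every
metric space and under arbitrary tie-breaking. Posted prices therefore attain
exactly the optimal deterministic competitive ratio of online metric matching.
Both bounds are tight.
\end{abstract}

\noindent\emph{Key words:} online transportation, online metric matching,
dynamic pricing, competitive ratio

\section{Introduction}\label{sec:intro}

When a scarce resource is spread over several locations, the use of one unit
today can raise the cost of serving tomorrow's demand. Parking is the standard
example. Drivers arrive one at a time, each must be placed immediately in one
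of $k$ garages of limited capacity, and the social cost is the total distance
between the drivers' destinations and their garages. This is the \emph{online
transportation problem}. With unit capacities it is called \emph{online metric
matching}. If every driver takes the nearest free space, the social cost can
exceed the optimum by a factor that is exponential in $k$ \citep{KP93,KMV94}.

For unit capacities, a central operator can reduce this factor to $2k-1$, and
no deterministic rule does better \citep{KP93,KMV94}. This classical result
leaves two questions. Does the factor $2k-1$ survive when the capacities, and
hence the number of drivers, are arbitrarily large? \citet{KP98} conjectured
that it does. The best bounds of which we are aware are of the form $8k-O(1)$
\citep{HI25,AMPU25}. And does it survive when the operator cannot assign the
drivers, but can only post prices before each arrival? The study of such
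prices was begun by \citet{CEFJ15}. For general metric spaces, we know of no
published guarantee for them that improves on the exponential one. We answer
both questions in the affirmative.

Our prices resemble those that \citet{TX12} developed for electricity
markets, and we borrow their terminology. When cost is not separable over time, a price equal to the
instantaneous marginal cost is inefficient, and an action should also be
charged for its marginal effect on an ancillary cost that links consecutive
stages. In their setting the ancillary cost is that of following swings in
the load. In ours it is the work function $H_t$. Let $x$ be the vector of garage
loads after $t$ arrivals, and let $H_t(x)$ be the least cost at which these
$t$ drivers could have been served with loads $x$. Suppose that $x^*$
minimizes $H_t$, and that the later destinations are exactly the spaces that
$x^*$ leaves free. The offline optimum then pays nothing more, whereas the
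triangle inequality shows that the actual system must pay at least
$H_t(x)-H_t(x^*)$. Thus $H_t$ measures a cost that past choices can impose on
future drivers. This suggests that driver $t$, who finds loads $x$ and enters
garage $s$, should pay
\begin{equation}\label{eq:intro}
H_t(x+e_s)-H_{t-1}(x),
\end{equation}
where $e_s$ is the unit vector of $s$.

The charge \eqref{eq:intro} answers the first question. It is an ex post
charge, since it depends on the driver's destination. To answer the second
question, we replace it by a single price vector that limits the same marginal
cost for all possible destinations at once.

\subsection{Summary of contributions}

The paper is organized around the following results.
\begin{itemize}
\item[(a)] We formulate the online transportation problem with convex
occupancy costs (Section \ref{sec:model}), and a mechanism that charges the
marginal occupancy cost plus the marginal ancillary cost (Section
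\ref{sec:PM}).
\item[(b)] We show that this mechanism is $(2k-1)$-competitive for any
capacities and any number of drivers (Theorem \ref{thm:post} in Section
\ref{sec:post}). The case of zero occupancy costs is the conjecture of
\citet{KP98}.
\item[(c)] We construct posted prices, computable in polynomial time, that
are $(2T-1)$-competitive for $T$ drivers in every metric space (Theorem
\ref{thm:ante} in Section \ref{sec:ante}). For online metric matching, this
equals the best ratio of any deterministic centralized algorithm.
\end{itemize}
The proofs are given in Appendices \ref{app:post} and \ref{app:ante}. Apart
from elementary facts about shortest paths, they are self-contained.

\subsection{Related literature}

Our results belong to two lines of research, one on online assignment and one
on posted prices.

On the assignment side, the optimal deterministic ratio for unit capacities is
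due to \citet{KP93} and \citet{KMV94}. Splitting garages into single spaces
gives a bound that grows with the total capacity. \citet{HI25} obtained the
first bound linear in the number of garages, namely $8k-5$, and
\citet{AMPU25} gave a simpler algorithm with a bound of the same form.
Randomized algorithms can do much better for online metric matching
\citep{MNP06,BBGN14}; we consider only deterministic ones.

The assignment rule induced by \eqref{eq:intro} is not new. It is the work
function algorithm, which \citet{KN03} studied for matching on the line. For
the $k$-server problem, this algorithm was analyzed by \citet{KoPa95}, and
\citet{CKZ26} recently showed that it is optimal. Steps 1 and 3 of Appendix
\ref{app:post} are counterparts of the quasiconvexity and duality lemmas of
\citet{KoPa95}, and our accounting is modeled on that of \citet{K99}, who uses
one potential for each offline server. What is new is that one potential for
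each \emph{garage} suffices, whatever its capacity, and that these potentials
add up to the sharp constant.

On the pricing side, \citet{CEFJ15} gave posted prices for metrical task
systems, for special cases of the $k$-server problem, and for matching on the
line. Their $k$-server result was extended to trees by \citet{CEFJ19}. For
matching, randomized prices with polylogarithmic ratios are known for a
special class of instances on trees \citep{BGKP20}, for spiders \citep{BGP21},
and for the line \citep{AAP23}. These schemes rely on the geometry of trees,
where an algorithm can be implemented by prices if and only if it is monotone
\citep{BGKP20}. Our scheme is deterministic and uses only the triangle
inequality. That prices lose nothing in our setting should not be taken for
granted: for scheduling on unrelated machines, they are much weaker than
centralized algorithms \citep{FFR17}.

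We obtain our prices from a graph without negative cycles. This device goes
back to \citet{R87}. It was used for dynamic pricing in matching markets by
\citet{CEFF16}, where the valuations are known and only the arrival order is
not. Here the destinations themselves are unknown, and the main work is to
prove that the graph has no negative cycle.

\section{Model}\label{sec:model}

An instance consists of the following elements.
\begin{enumerate}
\item There is a \textbf{metric space} with distance $d$, and a set $S$ of $k$
\textbf{garages} located in it. Distinct garages may share a location.

\item Garage $s$ has a positive integer \textbf{capacity} $B_s$. A
\textbf{load vector} is an integer vector $x$ with $0\le x_s\le B_s$ for all
$s$. We write $\mathcal X_t$ for the set of load vectors with $\sum_s x_s=t$.

\item The $i$th car to enter garage $s$ causes a \textbf{marginal occupancy
cost} $c_s(i)\ge0$. The total occupancy cost is
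$C(x)=\sum_s\sum_{i=1}^{x_s}c_s(i)$.

\item At each stage $t=1,\ldots,T$, where $T\le\sum_sB_s$, a \textbf{driver}
arrives with destination $r_t$. The destinations are arbitrary points of the
metric space. Neither they nor $T$ are known in advance.

\item Driver $t$ is irrevocably placed in a garage $s_t$ that is
\textbf{open}, that is, not yet full. The load vector becomes
$x^t=x^{t-1}+e_{s_t}$, where $x^0=0$.

\item The \textbf{social cost} after $t$ stages is
\[
J_t=\sum_{\tau=1}^t d(r_\tau,s_\tau)+C(x^t).
\]

\item For $x\in\mathcal X_t$, the \textbf{ancillary cost} is
\[
H_t(x)=C(x)+\min_N\sum_{\tau=1}^t d(r_\tau,N(\tau)),
\]
where $N$ ranges over the assignments of drivers $1,\ldots,t$ to garages with
load vector $x$. The \textbf{offline optimum} is
$\OPT_t=\min_{x\in\mathcal X_t}H_t(x)$.
\end{enumerate}
It follows from the definitions that
\begin{equation}\label{eq:sandwich}
\OPT_t\le H_t(x^t)\le J_t .
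\end{equation}
A rule is \textbf{$\alpha$-competitive} if $J_T\le\alpha\,\OPT_T$ for every
sequence of destinations. We make the following assumption throughout.

\begin{assumption}\label{A:convex}
For every garage $s$, we have $c_s(1)\le c_s(2)\le\cdots\le c_s(B_s)$.
\end{assumption}

The classical online transportation problem is the case $C\equiv0$. Online
metric matching has, in addition, $B_s=1$ for all $s$. When prices are used,
we adopt three conventions.
\begin{itemize}
\item[(a)] A driver chooses an open garage that minimizes distance plus price.
Ties are broken arbitrarily, and our bounds hold for every resolution of them.
\item[(b)] Payments are transfers and are not part of the social cost. Adding
a constant to all prices of a stage changes no choice, so prices can be made
nonnegative.
\item[(c)] The operator knows the destinations and choices of past drivers, as
in \citet{BGKP20} and \citet{AAP23}. We do not treat the more restrictive
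setting, discussed by \citet{CEFJ15}, in which only occupancy is observed.
\end{itemize}

\section{The Pricing Mechanism}\label{sec:PM}

Marginal cost pricing would charge a driver only for the occupancy cost that
she causes. The next example shows what this misses.

\begin{example}\label{ex:line}
Three garages of unit capacity are located at the points $-2$, $0$, and $2$ of
the real line, and $C\equiv0$, so that marginal cost prices are zero. Let the
destinations be $-1$, $0$, and $2$. The first driver may take the garage at
$0$, and the second the garage at $2$. The third must then use the garage at
$-2$. The social cost is $1+2+4=7$, and the optimum is $1$.

The second driver is indifferent between her two options, but their ancillary
costs differ. If the garages at $0$ and $-2$ are occupied, then $H_2=1$. If
those at $0$ and $2$ are occupied, then $H_2=3$. A driver who is charged this
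difference takes the garage at $-2$, and the social cost falls to $3$.
\hfill$\square$
\end{example}

Accordingly, for each garage $s$ that is open at stage $t$, we set
\begin{equation}\label{eq:prices}
p_t(s)=c_s(x^{t-1}_s+1),\qquad q_t(s)=H_t(x^{t-1}+e_s)-H_{t-1}(x^{t-1}).
\end{equation}
The \textbf{ex post mechanism} charges $p_t(s)+q_t(s)$, so that driver $t$
minimizes
\begin{equation}\label{eq:u}
u_t(s)=d(r_t,s)+p_t(s)+q_t(s).
\end{equation}
The price $q_t(s)$ depends on $r_t$. The mechanism therefore requires that the
current destination be observed, and we do not claim that drivers would report
it truthfully. Viewed as an assignment rule, it is a deterministic online
algorithm that solves $O(k)$ minimum cost flow problems per stage.

However the garages $s_\tau$ are chosen, the prices in \eqref{eq:prices}
telescope, and we have
\begin{equation}\label{eq:telescope}
\sum_{\tau=1}^t u_\tau(s_\tau)=J_t+H_t(x^t)\ \ge\ J_t+\OPT_t .
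\end{equation}
Both of our theorems are proved by bounding the left-hand side.

\section{Optimality of Ex Post Prices}\label{sec:post}

We first recall the lower bound of \citet{KP93} and \citet{KMV94}.

\begin{example}\label{ex:star}
Place $k$ garages of unit capacity at the leaves of a star with unit edges,
and let $C\equiv0$. The first destination is the center. Each later
destination is the garage that has just been taken. For $T\le k$, every
deterministic rule has $J_T=2T-1$. On the other hand $\OPT_T=1$, since the
first driver can be sent to $s_T$ and every other driver to her own
destination. \hfill$\square$
\end{example}

The ex post mechanism meets this bound for all capacities.

\begin{theorem}\label{thm:post}
Suppose that Assumption \ref{A:convex} holds, and that each driver $t$ is
placed in an open garage that minimizes $u_t$.
\begin{itemize}
\item[(a)] We have $J_T\le(2k-1)\OPT_T$.
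\item[(b)] If $C\equiv0$, and $j$ garages are full when the last driver
arrives, then $J_T\le(2j+1)\OPT_T$.
\end{itemize}
In particular, the optimal deterministic competitive ratio of the online
transportation problem with $k$ garages is exactly $2k-1$.
\end{theorem}

The proof is in Appendix \ref{app:post}. For each garage $z$, it considers an
auxiliary offline problem in which every driver must continue from her garage
to $z$, and pays for the detour. The value of this problem never decreases and
never exceeds $2\OPT_T$. Its increments pay for all the drivers whom the
optimum sends to $z$, however many they are.

\section{Optimality of Posted Prices}\label{sec:ante}

We now require the prices to be fixed before the driver appears.

\begin{definition}
A \textbf{posted price scheme} assigns to each garage that is open at stage
$t+1$ a price that depends only on $r_1,\ldots,r_t$ and $s_1,\ldots,s_t$.
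\end{definition}

\subsection{Construction of the prices}\label{sec:construct}

We describe the scheme for unit capacities and $C\equiv0$, and refer to the
garages as \emph{spots}. Step 1 of Appendix \ref{app:ante} reduces the general
model to this case.

The first driver faces zero prices. Suppose that $t\ge1$ drivers have parked.
Let $R$ be the multiset of their destinations, $U$ the set of occupied spots,
and $F=S\setminus U\neq\emptyset$ the set of free spots. For multisets $X$ and
$X'$ of equal size, let $W(X,X')$ be the least total distance of a perfect
matching between them. We use $+$ for the union of multisets, and abbreviate
\[
\OPT=\OPT_t,\qquad H=H_t(x^t)=W(R,U).
\]
If the next driver has destination $r$ and takes $s\in F$, then $u_{t+1}(s)$
equals
\[
u(r,s)=d(r,s)+W(R+r,U+s)-H .
\]

Let $M$ be a matching of the drivers to $U$ with cost $H$, and let $O$ be an
assignment of the drivers to distinct spots with cost $\OPT$. Define
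$g:U\to S$ by $g(z)=O(M^{-1}(z))$. We choose $O$ so that the only cycles of $g$
are fixed points, and we denote the set of fixed points by $Y$.

The \textbf{displacement graph} has vertex set $S$. If $z=O(i)$ for a driver
$i$, there is an arc from $z$ to every other spot $z'$, of length
$d(r_i,z')-d(r_i,z)$. The spots not used by $O$ have no outgoing arcs and are
called \emph{sinks}. The \textbf{displacement cost} $\Delta(z)$ is the length
of a shortest path from $z$ to a sink. If $z$ is not a sink, we fix such a
path with the fewest arcs, and let $h(z)$ be its second vertex. For $z\in U$,
let
\[
f(z)=\begin{cases}h(z),& z\in Y,\\ g(z),& z\in U\setminus Y.\end{cases}
\]
The \textbf{reference spot} $\sigma(b)$ of $b\in S$ is the first free spot in
the sequence $b,f(b),f(f(b)),\ldots$. Step 2 of Appendix \ref{app:ante} shows
that all of these objects are well defined.

We would like a driver whose destination is near $b$ to take $\sigma(b)$. We
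do not insist on this, and we discourage another choice only to the extent
that it is costly. For $b\in S$ and $s\in F$, define the \textbf{excess}
\begin{equation}\label{eq:excess}
v(b,s)=u(b,s)-2\OPT-2(t+1)\Delta(b).
\end{equation}
The scheme posts any vector $\pi\in\mathbb R^F$ that satisfies
\begin{equation}\label{eq:system}
d(b,s)+\pi_s\ \ge\ d(b,\sigma(b))+\pi_{\sigma(b)}+\frac{v(b,s)}{t+1},
\qquad\text{whenever } v(b,s)>0 .
\end{equation}
This is a finite system, even when the metric space is infinite.

\subsection{The competitive ratio}

\begin{theorem}\label{thm:ante}
Suppose that Assumption \ref{A:convex} holds. There is a deterministic posted
price scheme under which
\[
J_T\le(2T-1)\OPT_T,
\]
for every $T$, every sequence of destinations, and every resolution of ties.
The prices of each stage can be computed with a number of arithmetic
operations that is polynomial in $\sum_sB_s$. For online metric matching, the
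system \eqref{eq:system} is feasible at every stage, and the scheme of Section
\ref{sec:construct} has these properties.
\end{theorem}

The proof is in Appendix \ref{app:ante}. A posted price scheme, together with
a fixed tie-breaking rule, is an online algorithm. By Example \ref{ex:star},
the best deterministic ratio of posted prices for online metric matching with
$k$ spots is therefore exactly $2k-1$.

The feasibility of \eqref{eq:system} comes from two separate arguments. Along
a cycle of at most $t+1$ constraints, the paths that lead to the reference
spots are disjoint, so that they share a single copy of the offline optimum. A
longer cycle could be negative only if $H$ exceeded $t\cdot\OPT$, and the
guarantee for the earlier stages rules this out.

\section{Conclusion and Future Directions}

Charging a driver for her marginal effect on a suitable ancillary cost yields
the optimal deterministic competitive ratio, $2k-1$, for online transportation
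with arbitrary capacities and convex occupancy costs. For online metric
matching, the same ratio is attained by prices that are posted in advance and
require no report from the current driver.

Our two results do not combine automatically. The bound of Theorem
\ref{thm:ante} grows with the number of drivers, and we do not know whether
posted prices attain $2k-1$ for arbitrary capacities. It would also be
interesting to allow capacity constraints that couple several locations, as
when charging stations for electric vehicles share a feeder. Our exchange
argument uses the separability of the constraints and does not cover that
case.

\newpage
\appendix

\section{Proof of Theorem \ref{thm:post}}\label{app:post}

Step 1 establishes an exchange property of the ancillary cost. Step 2
introduces one auxiliary problem for each garage. Step 3 bounds $u_t(s_t)$ by
the increment of any one of these problems, and Step 4 adds up the stages.

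\step{1}{For every $x\in\mathcal X_{t-1}$ and $y\in\mathcal X_t$, there is a
garage $s$ with $x_s<y_s$ and}
\begin{equation}\label{eq:exchange}
H_t(x+e_s)+H_{t-1}(y-e_s)\le H_{t-1}(x)+H_t(y).
\end{equation}

Let $M$ and $N$ be assignments that attain $H_{t-1}(x)$ and $H_t(y)$. Form a
directed multigraph on $S$, with loops allowed, that has an arc from $M(\tau)$
to $N(\tau)$ for each driver $\tau<t$. Start at $N(t)$ and follow unused arcs
for as long as possible. Let $s$ be the garage at which the walk stops.

All $x_s$ arcs that leave $s$ have been used, so the walk has visited $s$
exactly $x_s+1$ times. Each visit corresponds to a different driver whom $N$
assigns to $s$, where the start of the walk corresponds to driver $t$. Hence
$x_s+1\le y_s$.

Now exchange the garages $M(\tau)$ and $N(\tau)$ of every driver $\tau$ whose
arc lies on the walk, and transfer driver $t$, with her garage $N(t)$, from
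$N$ to $M$. The changes in the loads telescope along the walk. The two new
assignments thus have load vectors $x+e_s$ and $y-e_s$, and their combined
distance is that of $M$ and $N$. The combined occupancy cost changes by
$c_s(x_s+1)-c_s(y_s)$, which is nonpositive by Assumption \ref{A:convex}. This
proves \eqref{eq:exchange}.

\step{2}{The auxiliary values are nondecreasing and are bounded in terms of
the optimum.}

For $z\in S$, define
\begin{equation}\label{eq:psi}
\Psi_t(z)=\min_{y\in\mathcal X_t}\Big\{H_t(y)+C(y)+\sum_{s\in S}y_s\,d(s,z)\Big\}
-\sum_{\tau=1}^t d(r_\tau,z).
\end{equation}
Equivalently, $\Psi_t(z)$ is the minimum of
\begin{equation}\label{eq:detour}
2C(y)+\sum_{\tau=1}^t\big[d(r_\tau,N(\tau))+d(N(\tau),z)-d(r_\tau,z)\big]
\end{equation}
over all feasible assignments $N$ of the first $t$ drivers, where $y$ is the
load vector of $N$. Every bracket is nonnegative, and removing a driver does
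not increase the occupancy cost. Therefore
\begin{equation}\label{eq:mono}
0=\Psi_0(z)\le\Psi_1(z)\le\cdots\le\Psi_T(z).
\end{equation}

Fix an optimal assignment of all $T$ drivers. Let $o_\tau$ be the garage that
it gives to driver $\tau$, let $D^*=\sum_\tau d(r_\tau,o_\tau)$, and let $C^*$
be its occupancy cost, so that $\OPT_T=D^*+C^*$. For this assignment, the
bracket of driver $\tau$ in \eqref{eq:detour} is at most $2d(r_\tau,o_\tau)$,
and it is zero when $z=o_\tau$. It follows that
\begin{equation}\label{eq:psibound}
\Psi_T(z)\le2\OPT_T\quad\text{for all }z,\qquad\qquad
\sum_{z\in S}\Psi_T(z)\le2(k-1)D^*+2kC^* .
\end{equation}

\step{3}{For every stage $t$ and every garage $z$,}
\begin{equation}\label{eq:stage}
u_t(s_t)\le\Psi_t(z)-\Psi_{t-1}(z)+2d(r_t,z).
\end{equation}

Let $y$ attain the minimum in \eqref{eq:psi}, and let $s$ be the garage that
Step 1 provides for $x=x^{t-1}$ and $y$. Since $x_s<y_s\le B_s$, this garage
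is open. By the choice of $s_t$, Eq.\ \eqref{eq:exchange}, and Assumption
\ref{A:convex},
\[
u_t(s_t)\le u_t(s)\le d(r_t,s)+c_s(y_s)+H_t(y)-H_{t-1}(y-e_s).
\]
Using $y-e_s$ as a candidate in the definition of $\Psi_{t-1}(z)$, we also
have
\[
\Psi_t(z)-\Psi_{t-1}(z)\ge H_t(y)-H_{t-1}(y-e_s)+c_s(y_s)+d(s,z)-d(r_t,z).
\]
Eq.\ \eqref{eq:stage} follows from these two inequalities and
$d(r_t,s)\le d(r_t,z)+d(s,z)$.

\step{4}{Summation over the stages.}

We apply \eqref{eq:stage} with $z=o_t$. By \eqref{eq:mono}, adding the
increments of the other garages can only increase the right-hand side. Eqs.\
\eqref{eq:telescope} and \eqref{eq:psibound} then give
\[
J_T+\OPT_T\le\sum_{t=1}^Tu_t(s_t)\le\sum_{z\in S}\Psi_T(z)+2D^*
\le2k(D^*+C^*)=2k\,\OPT_T,
\]
which proves part (a).

For part (b), let $Z$ be the set of the $j$ garages that are full when the
last driver arrives. If $o_t\in Z$, we use \eqref{eq:stage} with $z=o_t$. If
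$o_t\notin Z$, then $o_t$ is open at stage $t$. Since $C\equiv0$, we have
$q_t(o_t)\le d(r_t,o_t)$, and hence $u_t(s_t)\le u_t(o_t)\le2d(r_t,o_t)$.
Thus
\[
J_T+\OPT_T\le\sum_{z\in Z}\Psi_T(z)+2\OPT_T\le(2j+2)\OPT_T .
\]
The last assertion of the theorem follows from part (a) and Example
\ref{ex:star}. \hfill$\square$

\section{Proof of Theorem \ref{thm:ante}}\label{app:ante}

Step 1 reduces the problem to online metric matching. In Steps 2--5 we fix
$t\ge1$ and use the notation of Section \ref{sec:construct}. Steps 2 and 3
establish the properties of the reference spots. Step 4 shows that prices
exist as long as $H\le t\cdot\OPT$, and Step 5 bounds the cost of any choice
that a driver can make under them. Step 6 closes the induction.

We allow distinct points to be at distance zero. For multisets $X$ and $X'$ of
equal size, and points $a$ and $a'$, we have
\begin{equation}\label{eq:cancel}
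\big|W(X+a,X'+a')-W(X,X')\big|\le d(a,a').
\end{equation}
For one direction, add the pair $(a,a')$ to a matching of $X$ and $X'$. For
the other, delete $a$ and $a'$ from a matching of the larger multisets. If
they were not paired with each other, pair their former partners and apply the
triangle inequality. We will also use the fact that moving one point by a
distance $\rho$ changes $W$ by at most $\rho$.

\step{1}{It suffices to treat unit capacities and $C\equiv0$.}

Replace each garage $s$ by spots $(s,1),\ldots,(s,B_s)$, where $(s,i)$ is a
new point joined to the location of $s$ by an edge of length $c_s(i)$. The
distance from a destination $r$ to $(s,i)$ is $d(r,s)+c_s(i)$. Given prices
$\pi$ on the free spots, post at garage $s$ the minimum of
$c_s(i)+\pi_{(s,i)}$ over its free spots. When a driver enters $s$, record her
as taking a spot that attains this minimum. That spot minimizes her distance
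plus price among all free spots.

By Assumption \ref{A:convex}, any $m$ spots of garage $s$ have total edge
length at least $\sum_{i=1}^mc_s(i)$, with equality for the first $m$ spots.
Hence the two instances have the same offline optimum, and the social cost of
the original instance is at most that of the new one.

\step{2}{The construction is well defined, and $\Delta\ge0$. Moreover, if
$\OPT(r)$ denotes the offline optimum after a further driver with destination
$r$ has arrived, there is a spot $b$ such that}
\begin{equation}\label{eq:anchor}
d(r,b)+\Delta(b)\le\OPT(r)-\OPT .
\end{equation}

Start with any optimal $O$. On a cycle of $g$, the assignments $M$ and $O$
place the same set of drivers on the same set of spots. By the optimality of
$M$, replacing $O$ by $M$ on these drivers does not increase the cost of $O$.
It turns the cycle into fixed points and leaves the rest of $g$ unchanged.
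Doing so for every cycle yields an $O$ of the required kind.

Sinks exist because $|S|>t$. Moving the drivers of $O$ along a simple cycle of
the displacement graph, or along a simple path that ends at a sink, gives a
feasible assignment. Its cost exceeds $\OPT$ by the length of the cycle or
path. These lengths are therefore nonnegative, so that $\Delta$ is well
defined and nonnegative. For $z=O(i)$, we have
\begin{equation}\label{eq:h}
d(r_i,h(z))=d(r_i,O(i))+\Delta(z)-\Delta(h(z)).
\end{equation}
Iterating $h$ leads to a sink, since the least number of arcs on a shortest
path decreases at each step.

The set $Y$ contains no sink. Hence the sequence $b,f(b),f(f(b)),\ldots$ is
outside $Y$ after finitely many steps. Since $g$ is injective and fixes $Y$,
it maps $U\setminus Y$ into $S\setminus Y$, and the sequence never returns to
$Y$. Since $g$ has no cycle in $U\setminus Y$, the sequence reaches $F$. Thus
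$\sigma$ is well defined.

To prove \eqref{eq:anchor}, let $O'$ attain $\OPT(r)$, and let $b$ be the spot
that it gives to the new driver. The map $z\mapsto O'(O^{-1}(z))$ is defined
on the spots that are not sinks. It is injective, and $b$ is not in its range.
Iterating it from $b$ therefore traces a simple path of the displacement graph
that ends at a sink. (The path has no arcs if $b$ is a sink.) Its length
$\lambda$ is at least $\Delta(b)$. Remove the new driver from $O'$, and return
the drivers on this path to their spots under $O$. The result is a feasible
assignment of the first $t$ drivers, with cost $\OPT(r)-d(r,b)-\lambda$. This
cost is at least $\OPT$, which gives \eqref{eq:anchor}.

\step{3}{Let $A\subseteq S$ be a set on which $\sigma$ is injective, and let
$\Delta(A)=\sum_{b\in A}\Delta(b)$. Then}
\begin{align}
\sum_{b\in A}d(b,\sigma(b))&\le H+\OPT+\Delta(A),\label{eq:length}\\
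\sum_{b\in A}d(b,\sigma(b))+W\big(R+A,\,U+\sigma(A)\big)-H
&\le2\OPT+2\Delta(A).\label{eq:joint}
\end{align}

For $b\in A$, let $Q_b$ be the path $b,f(b),\ldots,\sigma(b)$. Two such paths
with a common vertex have the same endpoint. The paths $Q_b$, $b\in A$, are
therefore disjoint. Let $I_b$ be the set of drivers $i$ such that $M(i)$ lies
on $Q_b$, and let $I$ be the union of these disjoint sets. Define
\[
K=\sum_{i\in I}d(r_i,M(i)),\qquad L=\sum_{i\in I}d\big(r_i,f(M(i))\big).
\]
Clearly $K\le H$.

If $M(i)\notin Y$, then $f(M(i))=O(i)$. If $M(i)\in Y$, then $M(i)=O(i)$ and
\eqref{eq:h} applies. By Step 2, the vertices of $Q_b$ that belong to $Y$ form
an initial segment of $Q_b$, possibly empty. The terms involving $\Delta$ in
\eqref{eq:h} telescope along this segment. Since $\Delta\ge0$, we obtain
\[
\sum_{i\in I_b}d\big(r_i,f(M(i))\big)\le\sum_{i\in I_b}d(r_i,O(i))+\Delta(b).
\]
Summing over $b\in A$ gives $L\le\OPT+\Delta(A)$.

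The triangle inequality along the paths gives
\[
\sum_{b\in A}d(b,\sigma(b))\le K+L,
\]
and \eqref{eq:length} follows. Next, start from $M$, move each driver $i\in I$
from $M(i)$ to $f(M(i))$, and match each point $b\in A$ to the spot $b$ at zero
cost. Because the paths are disjoint, this is a perfect matching between $R+A$
and $U+\sigma(A)$. Hence
\[
W\big(R+A,\,U+\sigma(A)\big)\le H-K+L .
\]
Adding the last two displays bounds the left-hand side of \eqref{eq:joint} by
$2L$, which proves \eqref{eq:joint}.

\step{4}{If $H\le t\cdot\OPT$, then the system \eqref{eq:system} has a
solution.}

Form a directed multigraph on $F$, with loops allowed. For each pair $(b,s)$
with $v(b,s)>0$, it has an arc from $s$ to $\sigma(b)$ of length
\[
d(b,s)-d(b,\sigma(b))-\frac{v(b,s)}{t+1}.
\]
The system \eqref{eq:system} states that $\pi_{\sigma(b)}-\pi_s$ is at most
this length, for every arc. If no simple cycle has negative length, a solution
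is obtained by letting $\pi_s$ be the least length of a walk, possibly empty,
that ends at $s$.

Consider a simple cycle with $m\ge1$ arcs. It is given by pairs
$(b_1,a_1),\ldots,(b_m,a_m)$, where the $a_\ell$ are distinct free spots,
$\sigma(b_\ell)=a_{\ell+1}$ with indices taken modulo $m$, and
$v(b_\ell,a_\ell)>0$. The $b_\ell$ are then distinct, $\sigma$ is injective on
$A=\{b_1,\ldots,b_m\}$, and $\sigma(A)=\{a_1,\ldots,a_m\}$. Let
\[
\gamma=\sum_{\ell=1}^m\big[d(b_\ell,a_\ell)-d(b_\ell,\sigma(b_\ell))\big],
\qquad V=\sum_{\ell=1}^mv(b_\ell,a_\ell)>0 .
\]
We must show that $V\le(t+1)\gamma$.

\smallskip
\emph{Case 1: $m\le t+1$.} Fix $\ell$, and use \eqref{eq:cancel} to remove the
other $m-1$ pairs:
\[
W(R+b_\ell,U+a_\ell)\le W\big(R+A,\,U+\sigma(A)\big)+\sum_{j\ne\ell}d(b_j,a_j).
\]
Adding $d(b_\ell,a_\ell)-H$ to both sides and applying \eqref{eq:joint}, we
get
\[
u(b_\ell,a_\ell)\le\gamma+2\OPT+2\Delta(A).
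\]
We substitute this in \eqref{eq:excess} and sum over $\ell$, to obtain
\[
V\le m\gamma+2m\Delta(A)-2(t+1)\Delta(A)\le m\gamma .
\]
Since $V>0$, we have $\gamma>0$, and therefore $V\le(t+1)\gamma$.

\smallskip
\emph{Case 2: $m>t+1$.} By \eqref{eq:cancel}, we have
$u(b_\ell,a_\ell)\le2d(b_\ell,a_\ell)$. Together with \eqref{eq:length}, this
gives
\[
V\le2\gamma+2\big(H+\OPT+\Delta(A)\big)-2m\,\OPT-2(t+1)\Delta(A)\le2\gamma,
\]
because $H+\OPT\le(t+1)\OPT\le m\,\OPT$. Again $\gamma>0$. Since $t\ge1$, we
conclude that $V\le(t+1)\gamma$.

\step{5}{Suppose that $\pi$ satisfies \eqref{eq:system}, and that $s$ minimizes
$d(r,s)+\pi_s$ over $F$. Then}
\begin{equation}\label{eq:onestep}
u(r,s)\le2(t+1)\OPT(r)-2t\,\OPT .
\end{equation}

Let $b$ satisfy \eqref{eq:anchor}. Put $\rho=d(r,b)$ and
$\theta=d(r,s)-d(b,s)$, so that $|\theta|\le\rho$. The driver weakly prefers
$s$ to $\sigma(b)$, and hence
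\[
d(b,s)+\theta+\pi_s\le d(r,\sigma(b))+\pi_{\sigma(b)}
\le\rho+d(b,\sigma(b))+\pi_{\sigma(b)} .
\]
If $v(b,s)>0$, a comparison with \eqref{eq:system} shows that
\[
v(b,s)\le(t+1)(\rho-\theta).
\]
The same bound holds if $v(b,s)\le0$, because $\theta\le\rho$. Moving the new
destination from $b$ to $r$ changes its distance to $s$ by $\theta$, and
changes $W$ by at most $\rho$. Therefore,
\begin{align*}
u(r,s)&\le u(b,s)+\theta+\rho\\
&\le2\OPT+2(t+1)\Delta(b)+(t+2)\rho-t\theta\\
&\le2\OPT+2(t+1)\big(\Delta(b)+\rho\big)\\
&\le2\OPT+2(t+1)\big(\OPT(r)-\OPT\big).
\end{align*}
The second inequality uses \eqref{eq:excess} and the bound on $v(b,s)$, the
third uses $\theta\ge-\rho$, and the fourth is \eqref{eq:anchor}. This proves
\eqref{eq:onestep}.

\step{6}{For every $t\ge1$,}
\begin{equation}\label{eq:invariant}
J_t+H_t(x^t)\le2t\,\OPT_t .
\end{equation}

The first driver faces zero prices and takes a nearest spot. Thus
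$J_1=H_1(x^1)=\OPT_1$, and \eqref{eq:invariant} holds for $t=1$.

Suppose that \eqref{eq:invariant} holds for some $t<T$. By
\eqref{eq:sandwich}, it implies that $H_t(x^t)\le t\,\OPT_t$. Step 4 then shows
that the prices for the next stage exist. By \eqref{eq:telescope} and Step 5,
whichever minimizing spot the next driver takes,
\[
J_{t+1}+H_{t+1}(x^{t+1})=J_t+H_t(x^t)+u(r_{t+1},s_{t+1})
\le2(t+1)\OPT_{t+1}.
\]
This completes the induction. Since $H_T(x^T)\ge\OPT_T$, Eq.\
\eqref{eq:invariant} gives $J_T\le(2T-1)\OPT_T$.

Finally, let $n$ be the number of spots. The prices of one stage require
$O(n^2)$ minimum cost matchings, for $M$, $O$, and the values $u(b,s)$. They
also require two shortest path computations, for $\Delta$ and $\pi$, in graphs
with $O(n^2)$ arcs and no negative cycles. All of these take a number of
arithmetic operations that is polynomial in $n$. \hfill$\square$

\end{document}
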